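\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\A{\mathrm{A}}
\def\SS{\mathrm{S}}
\def\Aut{\mathrm{Aut}}
\def\PGL{\mathrm{PGL}}
\def\PSO{\mathrm{PSO}}
\def\PSp{\mathrm{PSp}}
\def\Sp{\mathrm{Sp}}
\def\Sym{\mathrm{Sym}}
\def\tr{\mathrm{tr}}
\def\h{\mathfrak{h}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Equivariantly exceptional Fano varieties split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{The ground field is $\C$ throughout.}

\begin{document}

\begin{abstract}
We prove that a Fano variety whose $\alpha$-invariant with respect to a
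finite group exceeds~$1$ is a product of a K-stable Fano variety and of
flag varieties taken from one finite list. If this invariant exceeds~$6$,
then the variety itself is K-stable. The constant~$6$ is sharp.
\end{abstract}

\maketitle

Let $X$ be a Fano manifold acted on by a finite group $G$. Tian
\cite{Ti87} attached to this action a number $\alpha_G(X)$, and showed
that $X$ is K\"ahler--Einstein once $\alpha_G(X)>\dim X/(\dim X+1)$.
Rubinstein \cite{Ru08} proved that the stronger inequality
$\alpha_G(X)>1$ forces the K\"ahler--Ricci iteration to converge, and
asked whether a finite group can achieve it on $\P^n$.

Cheltsov and Shramov \cite{ChSh09} related this question to the existence
of quotient singularities of dimension $n+1$ that are exceptional in the
sense of Shokurov. The answer is positive for $n\le 5$ and for $n=8$, and
negative for $n=6$ (see \cite{ChSh09}, \cite{ChSh10}, \cite{ChSh11} and
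the references there). In \cite{ChSh11} they suggested that it may be
negative for all large~$n$. One may also ask how large $\alpha_G(\P^n)$
can be. Thompson \cite{Th81} conjectured that a finite linear group always
has a semi-invariant whose degree is at most linear in the dimension. Tiep
proved this conjecture, and so obtained the following

\begin{theorem}[{\cite{Tiep}}]
\label{theorem:Tiep}
One has $\alpha_G(\P^n)\le 1184036$ for every $n$ and every finite
subgroup $G\subset\Aut(\P^n)$.
\end{theorem}

No such bound holds for all Fano varieties: there are K-stable ones whose
ordinary $\alpha$-invariant is doubly exponential in the dimension
(see~\cite{To24}). Unlike these, the projective space has continuous
symmetries. This leads to

\begin{question}
\label{question:main}
Which Fano varieties with infinite automorphism group admit a finite group
$G$ with $\alpha_G>1$? How large can $\alpha_G$ be on such a variety?
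\end{question}

We treat Question~\ref{question:main} in all dimensions, allowing
singularities and boundaries. A \emph{log Fano pair} is a projective
Kawamata log terminal pair $(X,\Delta)$ such that $L=-(K_X+\Delta)$ is an
ample $\Q$-divisor.

\begin{definition}
For a closed subgroup $\Gamma\subset\Aut(X,\Delta)$, let
$\alpha_\Gamma(X,\Delta)$ be the infimum of the numbers
$m\cdot\mathrm{lct}(X,\Delta;\mathfrak{b})$, where $mL$ is Cartier and
$\mathfrak{b}$ is the base ideal of a non-empty $\Gamma$-invariant linear
subsystem of $|mL|$.
\end{definition}

This number does not decrease when $\Gamma$ is enlarged. For a finite
group it is the infimum of the log canonical thresholds of invariant
effective $\Q$-divisors $D\sim_\Q L$, and on a Fano manifold it agrees with
Tian's invariant (see \cite[Appendix~A]{ChSh08}). By a \emph{simple flag
variety} we mean a variety $H/P$, where $H$ is a simple algebraic group and
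$P$ is a proper parabolic subgroup. Our main result is

\begin{theorem}
\label{theorem:main}
There is a finite set $\mathcal{F}$ of simple flag varieties with the
following property. Let $(X,\Delta)$ be a log Fano pair of any dimension,
and let $G\subset\Aut(X,\Delta)$ be a finite subgroup such that
$\alpha_G(X,\Delta)>1$. Then
$$
(X,\Delta)\cong F_1\times\ldots\times F_k\times(Y,\Delta_Y),
$$
where $k\ge 0$, every $F_i$ belongs to $\mathcal{F}$, and $(Y,\Delta_Y)$
is a point or a K-stable log Fano pair with finite automorphism group. If
$k\ge 1$, then $\alpha_G(X,\Delta)\le 6$, and equality is possible only
when every $F_i$ is $\P^1$.
\end{theorem}

\begin{corollary}
\label{corollary:six}
If a log Fano pair $(X,\Delta)$ has infinite automorphism group, or is not
K-stable, then $\alpha_G(X,\Delta)\le 6$ for every finite subgroup
$G\subset\Aut(X,\Delta)$.
\end{corollary}

The icosahedral group acting on $\P^1$ shows that $6$ cannot be lowered.
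One can read Corollary~\ref{corollary:six} as a statement about covers: if
the ordinary $\alpha$-invariant of a Fano variety exceeds $6$, then all its
quasi-\'etale Galois covers are K-stable. Theorem~\ref{theorem:main} also
has a local counterpart.

\begin{corollary}
\label{corollary:singularities}
There is an absolute constant $r_0$ with the following property. Let $Z$
be an affine variety with Kawamata log terminal singularities, and let
$O\in Z$ be a point. Suppose that a simple algebraic group of rank greater
than $r_0$ acts non-trivially on $Z$ and fixes~$O$. Let $G$ be any finite
group that acts on $Z$ freely in codimension one and fixes $O$. Then the
singularity of $Z/G$ at the image of $O$ is not exceptional.
\end{corollary}

No compatibility between the two actions is assumed here. The corollary
applies to determinantal varieties, to nilpotent cones, and to cones over
quadrics and Grassmannians. Its simplest instance, $Z=\C^{n+1}$, is the
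non-existence statement suggested in~\cite{ChSh11}.

Theorem~\ref{theorem:main} is assembled from three results. The first one
concerns groups of positive dimension.

\begin{theorem}
\label{theorem:splitting}
Let $(X,\Delta)$ be a log Fano pair, let $\Gamma\subset\Aut(X,\Delta)$ be
a closed subgroup, and let $M$ be its identity component. If
$\alpha_\Gamma(X,\Delta)>1$, then
$(X,\Delta)\cong F\times(Y,\Delta_Y)$, where $M$ acts transitively on $F$
and trivially on $Y$.
\end{theorem}

\begin{theorem}
\label{theorem:six}
Let $F$ be a simple flag variety, and let $G\subset\Aut(F)$ be a finite
subgroup. Then $\alpha_G(F)\le 6$, with equality if and only if
$F\cong\P^1$ and $G\cong\A_5$.
\end{theorem}

\begin{theorem}
\label{theorem:finite}
Up to isomorphism, there are only finitely many pairs $(F,G)$ such that
$F$ is a simple flag variety, $G\subset\Aut(F)$ is a finite subgroup, and
$\alpha_G(F)>1$.
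\end{theorem}

Let us compare these with earlier work. Odaka and Sano \cite{OS12} studied
how a large $\alpha$-invariant restricts the automorphism group. The
invariants of toric varieties, of varieties with a torus action of
complexity one, and of group compactifications were studied in
\cite{So05}, \cite{Su13} and \cite{De15}.
Theorem~\ref{theorem:splitting} makes no assumption on the size of the
orbits. Applied to $\P^n$, it explains in one stroke why imprimitive groups
(see \cite{Pr00}) and groups preserving a Segre variety (see
\cite[Example~3.25]{ChSh09}) have $\alpha_G\le 1$. The closest predecessor
of Theorems~\ref{theorem:six} and~\ref{theorem:finite} is
Theorem~\ref{theorem:Tiep}. We share with \cite{Tiep} the plan of reducing
to almost simple and extraspecial type groups and counting invariants.

Theorems~\ref{theorem:six} and~\ref{theorem:finite} depend on the
classification of finite simple groups, while
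Theorem~\ref{theorem:splitting} does not. We do not determine the smallest
possible set $\mathcal{F}$, nor an explicit value of $r_0$. By the results
quoted above, $\mathcal{F}$ must contain $\P^1,\ldots,\P^5$ and~$\P^8$.

\medskip

We now turn to the proofs, which go as follows. To prove
Theorem~\ref{theorem:splitting}, we take the isotypic component of the
anticanonical ring whose normalized highest weight is shortest, a choice
inspired by the theory of instability \cite{Ke78}. It maps $X$ to a flag
variety with log Calabi--Yau fibers, and connected linear groups act
trivially on such fibers. The same theorem then shows that a finite group
with $\alpha_G(F)>1$ is \emph{Lie primitive}. For these groups we find a
short orbit (Lemma~\ref{lemma:orbit}), which gives
Theorem~\ref{theorem:six}. In large rank we find an invariant
anticanonical divisor by a character estimate
(Lemma~\ref{lemma:character}), which gives Theorem~\ref{theorem:finite}.

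The first lemma is a variant of a well known fact.

\begin{lemma}
\label{lemma:measure}
Let $Z$ be a smooth projective variety, and let $B$ be a $\Q$-divisor with
simple normal crossing support and with coefficients less than $1$,
possibly negative. Suppose that $K_Z+B\sim_\Q 0$. Then a connected linear
algebraic group that acts on $Z$ preserving $B$ acts trivially.
\end{lemma}

\begin{proof}
Take a rational $k$-canonical form $\omega$ with divisor $-kB$. The measure
$|\omega|^{2/k}$ is finite, because the coefficients of $B$ are less
than~$1$. Every element of the group multiplies this measure by a constant,
and hence preserves it. The group is generated by copies of
$\mathbb{G}_a$ and $\mathbb{G}_m$. Suppose that one of them acts
non-trivially, and put $g=1\in\mathbb{G}_a$ or $g=2\in\mathbb{G}_m$. The
fixed locus of this subgroup has measure zero, and for every $z\in Z$ the
sequence $g^jz$ converges to a point of it. This contradicts the Poincar\'e
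recurrence theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:splitting}]
Fix $r\ge 2$ such that $rL$ is a very ample Cartier divisor. Put
$R_m=H^0(X,mL)$ for $m$ divisible by $r$. The group $\Gamma$ acts on the
ring $R=\bigoplus R_m$.

Consider a non-zero $\Gamma$-invariant subspace $\Lambda\subset R_m$, where
$m>0$. Let $\pi\colon\tilde X\to X$ be an $M$-equivariant log resolution of
$(X,\Delta)$ and of the base ideal of $\Lambda$. Let $E$ be the fixed part
of $\pi^*|\Lambda|$, and let $A$ be a general member of its free part.
Define $B$ by $K_{\tilde X}+B=\pi^*(K_X+\Delta)+E/m$. Then $B$ is
$M$-invariant and has simple normal crossing support. Its coefficients are
less than $1$, because $\alpha_\Gamma(X,\Delta)>1$. Moreover,
\begin{equation}
\label{equation:CY}
K_{\tilde X}+B+\frac{1}{m}A\sim_\Q 0.
\end{equation}

Take first for $\Lambda$ the subspace of $R_r$ fixed by the unipotent
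radical of $M$. Then $A$ is invariant under this radical, so the radical is
trivial by Lemma~\ref{lemma:measure}. Thus $M$ is reductive.

Choose a Borel subgroup of $M$ and a maximal torus $T$ in it. Choose a
rational scalar product on the weights that is invariant under the finite
group $N_\Gamma(T)/T$. Write $V_\lambda$ for the irreducible $M$-module of
highest weight $\lambda$. The highest weight vectors in $R$ span a finitely
generated domain. Hence the points $\lambda/m$ such that $V_\lambda$ occurs
in $R_m$ are exactly the rational points of a rational polytope. This
polytope has a unique point $\nu$ of minimal length, and $\nu$ is rational.
Pick $m$ such that $V_\lambda$ occurs in $R_m$ for $\lambda=m\nu$. Now let
$$
\Lambda=V_\lambda\otimes Q\subset R_m
$$
be the whole isotypic component, where $M$ acts trivially on $Q$. Since
$\nu$ is unique, the subspace $\Lambda$ is $\Gamma$-invariant.

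Let $F=M/P$ be the closed orbit in $\P(V_\lambda^\vee)$; it may be a point.
We claim that the image of the map $X\dashrightarrow\P(\Lambda^\vee)$ lies
in $F\times\P(Q^\vee)$. By the Borel--Weil theorem, the degree $j$ part of
the ideal of $F\times\P(Q^\vee)$ is the sum of all isotypic components of
$\Sym^j\Lambda$ other than $V_{j\lambda}\otimes\Sym^jQ$. The highest weight
$\lambda'$ of such a component is a sum of $j$ weights of $V_\lambda$, each
of length at most $|\lambda|$. As $\lambda'$ is dominant and differs from
$j\lambda$, we get $|\lambda'|<j|\lambda|$. By the choice of $\nu$, the
module $V_{\lambda'}$ does not occur in $R_{jm}$. So the ideal maps to zero
in $R$, as claimed.

We obtain an $M$-equivariant morphism $\phi\colon\tilde X\to F$ and an
$M$-invariant morphism $\tilde X\to\P(Q^\vee)$. Let $A'$ be the pull back
of a general hyperplane under the latter. Then $A'$ is $M$-invariant, and
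$A\sim A'+\phi^*\mathcal{O}_F(1)$. Put $B'=B+A'/m$. We have
$\tilde X=M\times^P\tilde Y$, where $\tilde Y$ is a fiber of $\phi$. This
fiber is smooth, and it is connected because $P$ is. Since $B'$ is
$M$-invariant, the pair $(\tilde X,B')$ is locally a product over $F$.
Therefore $B'|_{\tilde Y}$ has simple normal crossing support and
coefficients less than $1$, and $K_{\tilde Y}+B'|_{\tilde Y}\sim_\Q0$
by~\eqref{equation:CY}. By Lemma~\ref{lemma:measure}, the group $P$ acts
trivially on $\tilde Y$. Hence $\tilde X=F\times\tilde Y$.

Since $H^1(F,\mathcal{O}_F)=0$, one has $\pi^*(rL)=L_1\boxtimes L_2$. Both
factors are globally generated and big. As $F$ is homogeneous, $L_1$ is
ample. Passing to $\mathrm{Proj}$ of the section ring, we see that
$X=F\times Y$, where $Y=\mathrm{Proj}\bigoplus_jH^0(\tilde Y,L_2^j)$.
Finally, the divisor $\Delta$ is $M$-invariant, so it is pulled back
from~$Y$.
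\end{proof}

Assuming Theorems~\ref{theorem:six} and~\ref{theorem:finite} for the
moment, let us deduce the main results.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Put $M=\Aut^0(X,\Delta)$, and apply Theorem~\ref{theorem:splitting} to
$\Gamma=MG$. We get $(X,\Delta)\cong F\times(Y,\Delta_Y)$, and the group
$\Aut(Y,\Delta_Y)$ is finite by the choice of $M$. Since $M$ acts
faithfully and transitively on the projective variety $F$, it is a product
of adjoint simple groups $H_i$, and $F$ is the product of simple flag
varieties $F_i=H_i/P_i$.

The fibers of $X\to Y$ are the $M$-orbits. The fibers of $X\to F$ consist
of the points with a given stabilizer in $M$. Hence $G$ acts on $F$ and on
$Y$, and permutes the factors $F_i$. Multiplying invariant subsystems of
$|-m(K_Y+\Delta_Y)|$ by $|-mK_F|$, we see that
$\alpha_G(Y,\Delta_Y)\ge\alpha_G(X,\Delta)>1$. By Tian's criterion in the
form \cite[Corollary~1.3]{Zh21}, a log Fano pair of dimension $n$ with
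$\alpha_G>n/(n+1)$ for a reductive group $G$ is K-polystable. Having finite
automorphism group, the pair $(Y,\Delta_Y)$ is thus K-stable.

Let $G_i\subset\Aut(F_i)$ be the group induced by the stabilizer of the
$i$-th factor. Take a $G_i$-invariant effective $\Q$-divisor
$D_i\sim_\Q-K_{F_i}$, and let $D$ be the sum of the distinct
$G$-translates of its pull back to $X$. The class $L-D$ is semiample, so it
contains a $G$-invariant effective $\Q$-divisor. Therefore
$$
1<\alpha_G(X,\Delta)\le\alpha_{G_i}(F_i).
$$
It remains to apply Theorems~\ref{theorem:six} and~\ref{theorem:finite}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:singularities}]
Let $r_0$ be the largest rank of $\Aut^0(F)$ for $F\in\mathcal{F}$. Suppose
that the singularity of $Z/G$ is exceptional. Let $E'$ be the exceptional
divisor of its purely log terminal blow up, equipped with the different
$\Delta'$. By \cite[Theorem~4.9]{Pr00}, the pair $(E',\Delta'+D)$ is
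Kawamata log terminal for every effective $D\sim_\Q-(K_{E'}+\Delta')$. An
$\alpha$-invariant not exceeding $1$ is attained by a divisor (see
\cite[Theorem~1.7]{Bi21}), so $\alpha(E',\Delta')>1$.

The blow up lifts to a purely log terminal blow up of $O\in Z$, whose
exceptional pair $(E,\Delta_E)$ is a crepant Galois cover of $(E',\Delta')$
(see \cite{LX20}). Thus $\alpha_G(E,\Delta_E)>1$, and in particular
$(E,\Delta_E)$ is K-semistable. A singularity has at most one purely log
terminal blow up with K-semistable exceptional pair (see \cite{LX20}).
Hence our simple group acts on $(E,\Delta_E)$.

Suppose that this action is trivial. Then the group acts by characters,
hence trivially, on the graded pieces of the filtration of $\mathcal{O}(Z)$
by $\mathrm{ord}_E$. By complete reducibility it acts trivially on $Z$,
contrary to the assumption. So it maps non-trivially to
$\Aut^0(E,\Delta_E)$. By Theorem~\ref{theorem:main}, the latter is a
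product of groups of rank at most $r_0$, which is a contradiction.
\end{proof}

\medskip

It remains to prove Theorems~\ref{theorem:six} and~\ref{theorem:finite}.
From now on, $F$ is a simple flag variety of dimension $d$, and
$G\subset\Aut(F)$ is a finite subgroup with $\alpha_G(F)>1$.

Let $H$ be a minimal non-trivial connected closed subgroup of $\Aut(F)$
normalized by~$G$. A simple flag variety is not a product. So
Theorem~\ref{theorem:splitting}, applied to $HG$, shows that $H$ is
transitive, and hence adjoint and simple. Write $F=H/P$, let $\h$ be the
Lie algebra of $H$, and let $W$ be the Weyl group. Since $P$ is its own
normalizer, $G$ embeds in $\Aut(H)$. By construction, $G$ is \emph{Lie
primitive}: it normalizes no connected closed subgroup of $H$ other than
$1$ and $H$. Looking at centralizers, we get
\begin{equation}
\label{equation:no-fixed}
\h^N=0\quad\text{for every non-trivial normal subgroup $N\subset G$.}
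\end{equation}
An automorphism of $\h$ of finite order has non-zero fixed vectors, so such
an $N$ is never cyclic. As $\Aut(H)/H\subset\SS_3$, every minimal normal
subgroup of $G$ lies in $H$.

We call $H$ \emph{classical} if it is $\PGL_n$ with $n\ge2$, or $\PSp_n$
with $n\ge4$, or $\PSO_n$ with $n\ge7$. In this case $V=\C^n$ denotes the
natural projective representation, and $G_0\subset G$ is the subgroup of
elements induced by linear maps of $V$. We say that $G$ \emph{involves
triality} if $H=\PSO_8$ and the image of $G$ in $\SS_3$ contains an element
of order $3$; then $G_0$ has index $3$. Otherwise $G_0$ has index at most
$2$ for $H=\PGL_n$, and $G_0=G$ for the other groups (for $\PSO_8$ we
choose $V$ accordingly). For a positive integer $a$ and a prime $p$, write
$a=a_pa_{p'}$, where $a_p$ is the $p$-part of~$a$.

The next lemma is a form of the standard reduction theorem for subgroups of
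classical groups (cf.~\cite{Bo89}).

\begin{lemma}
\label{lemma:structure}
Let $H$ be classical. If $G$ does not involve triality, then one of the
following holds.
\begin{itemize}
\item[(M)] $H=\PSO_n$, and $G$ acts by signed permutations of an
orthonormal basis of $V$.
\item[(E)] $n=p^k$ for a prime $p$, and $G$ has a normal subgroup
$N\cong(\Z/p)^{2k}$ that lies in $H$ and is irreducible on $V$. Here $N$ is
its own centralizer in $\PGL_n$, its non-trivial elements have trace zero
on $V$, and $G_0/N\subset\Sp_{2k}(p)$.
\item[(S)] $S\subset G\subset\Aut(S)$ for a non-abelian simple group
$S\subset H$ that is irreducible on $V$.
\end{itemize}
If $G$ involves triality, then either $|G|_{2'}\le 3\cdot 2835$, or
$S\subset G\subset\Aut(S)$ for a non-abelian simple group $S\subset\PSO_8$.
\end{lemma}

\begin{proof}
Let $N$ be a minimal normal subgroup of $G$. If $H=\PGL_n$, then $N$ is
irreducible by~\eqref{equation:no-fixed}. In the other cases $N$ lies in no
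proper Levi subgroup, so it preserves no non-zero isotropic subspace. Hence
$V$ is an orthogonal sum of pairwise non-isomorphic non-degenerate
irreducible summands $V_i$, which are permuted by $G_0$. If $G=G_0$, then
$G$ normalizes the product of the connected isometry groups of the $V_i$.
So either $N$ is irreducible, or all $V_i$ are lines and we are in
case~(M).

Suppose that $N$ is abelian. If it is irreducible, then it is the image of
a Heisenberg group, and the assertions of (E) are standard. If $G$ involves
triality, then $N$ is a $2$-group, since the $V_i$ are self-dual. All $V_i$
have the same dimension $2^a$, and $N$ acts on each $\P(V_i)$ as a
Heisenberg group. Put $j=2^{3-a}$. Then $|G_0|_{2'}$ divides
$j!\,|\Sp_{2a}(2)|^j$. For $a=0,1,2,3$ the odd part of this number is
$315$, $243$, $2025$, $2835$, respectively.

Finally, suppose that no minimal normal subgroup is abelian. Let
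$S_1\times\ldots\times S_k\subset H$ be the socle of $G$, with $S_i$
simple. Let $M_i$ be the identity component of $C_H(C_H(S_i))$. These
groups commute pairwise and are permuted by $G$. Since $S_i$ is perfect,
the lifts to $\mathrm{GL}(V)$ of elements of $S_i$ and of $C_H(S_i)$
commute. Let $g$ be a lift of odd order of a non-trivial element of $S_i$,
chosen to be an isometry if $H\ne\PGL_n$. The traceless part of $g-g^{-1}$
is then a non-zero element of the Lie algebra of $M_i$. Thus every $M_i$ is
non-trivial, and $M_1\cdots M_k=H$. Since $H$ is simple, we get $k=1$, and
so $G\subset\Aut(S_1)$.
\end{proof}

In case (S), if $S$ preserves a quadric in $\P(V)$ and $n\ge7$, then
$H=\PSO_n$. Indeed, this quadric is unique, so $G$ normalizes its connected
automorphism group. We call $G$ \emph{permutational} if we are in case (M),
or in case (S) with $S=\A_{n+1}$ acting on the hyperplane $\sum x_i=0$ in
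$\C^{n+1}$.

\begin{lemma}
\label{lemma:permutational}
If $G$ is permutational and $n\ge 9$, then
$d\ge\max\big(10,\,n(n-2)/8\big)$.
\end{lemma}

\begin{proof}
We have $H=\PSO_n$. The space $V$ is $\C^n$ or the above hyperplane, the
quadratic form is $\sum x_i^2$, and $G$ acts by signed permutations of the
coordinates. The variety $F$ parametrizes flags of isotropic subspaces. Let
$k$ be the dimension of the largest one, and let $k'\ge0$ be that of the
preceding one.

Suppose that $4k\le n$. Let $p_I$ be the Pl\"ucker coordinates of the
largest subspace. The form $\sum_Ip_I^4$ is invariant under signed
permutations. It takes the value $4^k$ on the span of $k$ vectors
$(1,i,-1,-i)$ with disjoint supports, which is an isotropic subspace
of~$V$. So it defines a $G$-invariant divisor $D$ on $F$. The Pl\"ucker
class enters $-K_F$ with coefficient $n-k-k'-1\ge n-2k>4$. Hence $-K_F-D$
is ample, and $\alpha_G(F)\le1$, a contradiction.

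Thus $n/4<k\le n/2$. The isotropic Grassmannian has dimension
$k(2n-3k-1)/2$. This is a concave function of $k$, and in our range it is
at least $n(n-2)/8$. For $n=9$ it equals $12$ or $10$.
\end{proof}

Let us collect what we need from the classification of finite simple
groups. We follow the notation of \cite{Atlas}. Assertions (a) and (b)
below are read off from the list of all irreducible representations of
quasi-simple groups of degree at most $250$ in~\cite{HM}.

\begin{lemma}
\label{lemma:simple-groups}
Let $S$ be a non-abelian finite simple group with an irreducible projective
representation of degree $n\ge2$. For $n\ge9$, exclude the above
representation of $\A_{n+1}$. Put $o=|\Aut(S)|_{2'}$.
\begin{itemize}
\item[(a)] One has $o\le45$ if $n\le4$, $o\le405$ if $n=5$, and $o\le4725$
if $6\le n\le8$, with four exceptions. The exceptional triples $(S,n,o)$
are $(\A_7,4,315)$, $(U_4(2),4,405)$, $(U_4(3),6,25515)$ and
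$(O_8^+(2),8,127575)$.
\item[(b)] For $9\le n\le250$ the following bounds hold, except for
$(S,n,o)=(Suz,12,54729675)$. The last row shows the extremal group.
$$
\begin{array}{c|cccc}
n&9\text{--}11&12\text{--}20&21\text{--}39&40\text{--}250\\ \hline
o\le&13365&10^7&2\cdot10^{12}&10^{27}\\
&U_5(2)&S_6(3)&Co_1&S_{10}(3)
\end{array}
$$
\item[(c)] If $n>250$, then either $S=\A_m$ with $m\ge16$ and
$n\ge m(m-3)/2$, or
$$
|\Aut(S)|\le(2n+1)^{2\log_2(2n+1)+3}.
$$
In both cases $|\Aut(S)|<2^n$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of \textup{(c)}]
For $\A_m$ with $m\ge16$, use the minimal degrees found in \cite{Ra77} and
Schur's bound $2^{\lfloor(m-2)/2\rfloor}$ for spin representations. The
displayed bound exceeds $2^{187}$. So it holds for the smaller alternating
groups, for the sporadic groups, and for the finitely many exceptions to
the generic degree bounds of \cite{LaSe}. For any other classical group of
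absolute rank $r$ over $\mathbb{F}_q$, these bounds give $q^r\le2n+1$,
whence $|S|\le q^{r(2r+1)}\le(2n+1)^{2r+1}$ and
$|\mathrm{Out}(S)|\le(2n+1)^2$. For the other exceptional groups of Lie
type they give $|\Aut(S)|\le(2n+1)^{20}$.
\end{proof}

For exceptional algebraic groups we use the following known result. Its
first part is due to Borovik \cite{Bo89} and to Liebeck and Seitz
\cite{LS90}. Its second part is read off from the list in \cite{LS99},
reproduced in \cite[Theorem~0]{Li18}.

\begin{theorem}
\label{theorem:exceptional-groups}
Let $H$ be an adjoint group of exceptional type, and let $G\subset\Aut(H)$
be a finite Lie primitive subgroup. Then either $G$ is almost simple with
socle in $H$, or $G\cap H$ lies in one of the groups
$2^3.\mathrm{SL}_3(2)\subset\mathrm{G}_2$,
$3^3.\mathrm{SL}_3(3)\subset\mathrm{F}_4$,
$3^{3+3}.\mathrm{SL}_3(3)\subset\mathrm{E}_6$, or in one of the subgroups
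$5^3.\mathrm{SL}_3(5)$, $2^{5+10}.\mathrm{SL}_5(2)$,
$(\A_5\times\A_6).2^2$ of $\mathrm{E}_8$.

Every non-abelian finite simple subgroup $S\subset H$ satisfies
$|\Aut(S)|\le|\Aut(O_8^+(2))|<2\cdot10^9$. For $H=\mathrm{G}_2$ it is one
of $\A_5$, $L_2(7)$, $L_2(8)$, $L_2(13)$, $U_3(3)$.
\end{theorem}

Now we relate orders of groups to the $\alpha$-invariant. Let $e(F)$ be the
topological Euler characteristic of $F$; it divides $|W|$. Put
$$
b(F)=\frac{6^d(-K_F)^d}{d^d},\qquad q(F)=\frac{b(F)}{e(F)_2},\qquad
b_d=\frac{12^d\,d!}{d^d}.
$$

\begin{lemma}
\label{lemma:orbit}
If $G$ has an orbit of length less than $b(F)$, then $\alpha_G(F)<6$. This
is the case if $|G|_{p'}\,e(F)_p<b(F)$ for some prime $p$, and in
particular if $|G|_{2'}<q(F)$.
\end{lemma}

\begin{proof}
Let $k<b(F)$ be the length of an orbit. Choose a rational $t>d/6$ with
$kt^d<(-K_F)^d$. For large divisible $m$, the divisors in $|-mK_F|$ of
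multiplicity at least $mt$ along the orbit form a non-empty invariant
linear system. Hence $\alpha_G(F)\le d/t<6$.

Consider a Sylow $p$-subgroup of $G$. The union of its orbits of length
$p^j$ has Euler characteristic divisible by $p^j$. So it has an orbit of
length at most $e(F)_p$, and $G$ has an orbit of length at most
$|G|_{p'}\,e(F)_p$.
\end{proof}

Let $\Phi_P$ be the set of the $d$ roots of the unipotent radical of $P$,
and let $\lambda$ be their sum. Let $\rho$ be the half sum of all positive
roots. The Weyl group $W_P$ of the Levi factor permutes $\Phi_P$, and
$\lambda$ is the average of $2w\rho$ over $w\in W_P$.

\begin{lemma}
\label{lemma:volume}
One has $b(F)\ge b_d$. If $F$ is a projective space or a quadric, then
$b(F)\ge2\cdot6^d$.
\end{lemma}

\begin{proof}
The Weyl dimension formula gives
$(-K_F)^d=d!\prod_{\gamma\in\Phi_P}(\lambda,\gamma)/(\rho,\gamma)$. The
function $\sum_{\gamma\in\Phi_P}\log(\,\cdot\,,\gamma)$ is concave and
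$W_P$-invariant, so its value at $\lambda$ is at least its value at
$2\rho$. Thus $(-K_F)^d\ge2^dd!$. Projective spaces and quadrics have
$(-K_F)^d\ge2d^d$.
\end{proof}

We have $b_2=72$, $b_3=384$, $b_4=1944$, $b_5>9555$, $b_6=46080$, and
$$
b_7>2\cdot10^5,\quad b_8>10^6,\quad b_9>4.8\cdot10^6,\quad
b_{10}>2.2\cdot10^7,\quad b_{11}>10^8.
$$
Furthermore, $b_{d+1}/b_d=12(1+1/d)^{-d}>4.4$, so that $b_d>4.4^d$.

\begin{lemma}
\label{lemma:six-exceptional}
If $H$ is of exceptional type, or $H=\PSO_8$ and $d\ne6$, then
$\alpha_G(F)<6$.
\end{lemma}

\begin{proof}
We use Theorem~\ref{theorem:exceptional-groups} and
Lemma~\ref{lemma:orbit}. If $H=\mathrm{G}_2$, then
$|G|_{2'}\le273<b_5/4\le q(F)$. If $H$ is $\mathrm{F}_4$, $\mathrm{E}_6$ or
$\mathrm{E}_7$, then $d\ge15$ and $|G|<2\cdot10^9<b_{15}$. If
$H=\mathrm{E}_8$, then $d\ge57$ and $|G|<10^{12}<b_{57}$.

Let $H=\PSO_8$ and $d\ne6$. Either $d=9$ and $e(F)\in\{24,32\}$, or
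$d\ge10$ and $e(F)_2\le64$. So $q(F)>150000$. On the other hand,
$|G|_{2'}\le127575$ by Lemmas~\ref{lemma:structure}
and~\ref{lemma:simple-groups}.
\end{proof}

Triality permutes the three six-dimensional flag varieties of $\PSO_8$
cyclically. Hence Lemma~\ref{lemma:six-exceptional} covers all groups that
involve triality, and we disregard them from now on.

\begin{lemma}
\label{lemma:six-small}
If $H$ is classical and $3\le n\le8$, then $\alpha_G(F)<6$.
\end{lemma}

\begin{proof}
The table below lists the pairs $(d,e(F))$ for the smallest flag varieties,
a lower bound for the dimension of the others, and the resulting bound for
$q(F)$. The last column comes from Lemmas~\ref{lemma:structure}
and~\ref{lemma:simple-groups}(a), with the four exceptions left out.
$$
\begin{array}{c|c|c|c|c|c}
n&(d,e(F))&\text{other } d\ge&|W|_2\le&q(F)\ge&|G|_{2'}\le\\ \hline
3&(2,3)&3&2&72&45\\
4&(3,4)&4&8&96&45\\
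5&(4,5)&6&8&1944&405\\
6&(5,6),(6,8)&7&16&4777&4725\\
7&(5,6),(6,7),(6,8)&7&16&4777&4725\\
8&(6,8),(7,8)&9&128&5760&4725
\end{array}
$$
By Lemma~\ref{lemma:orbit}, only the exceptions remain.

Let $n=4$, and let $S$ be $\A_7$ or $U_4(2)$. We use $p=3$. If $d\ge4$,
then $|G|_{3'}\,e(F)_3\le640\cdot3<b_4$. If $d=3$, then $G\subset\PGL_4$,
where $S$ is its own normalizer. So $|G|_{3'}\,e(F)_3\le320<b_3$.

Let $n=6$ and $S=U_4(3)$. The representation is not self-dual, so
$H=\PGL_6$. If $F\ne\P^5$, then $d\ge8$ and $q(F)>10^6/16>25515$. If
$F=\P^5$, then $G$ lies in the image of Mitchell's reflection group
$6.U_4(3).2$, and it permutes the centers of the $126$ reflections.

Let $n=8$ and $S=O_8^+(2)$. Then $H=\PSO_8$, and by
Lemma~\ref{lemma:six-exceptional} we may assume that $F$ is a quadric in
$\P^7$. The normalizer of $S$ in $\PGL_8$ is the image of the Weyl group of
$\mathrm{E}_8$. It permutes the $120$ points given by the roots, which do
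not lie on $F$. The lines through pairs of these points cut out on $F$ an
invariant set of at most $120\cdot119<b_6$ points.
\end{proof}

\begin{lemma}
\label{lemma:six-large}
If $H$ is classical and $n\ge9$, then $\alpha_G(F)<6$.
\end{lemma}

\begin{proof}
Suppose first that $G$ is permutational. Then $|G|_{2'}$ divides $(n+1)!$
and $|W|_2$ divides $(n+1)!/2$. So $|G|_{2'}\,e(F)_2\le(n+1)!/2$. By
Lemma~\ref{lemma:permutational}, this is less than $b_d$. Indeed,
$11!/2<b_{10}$ and $12!/2<b_{13}$, while $(n+1)!/2<4.4^{\,n(n-2)/8}$ for
$n\ge12$.

For the other groups put $\tau(n)=2\cdot6^{n-2}/n$. We claim that
$q(F)\ge\tau(n)$. For $\P^{n-1}$ and for the quadric this follows from
Lemma~\ref{lemma:volume}, as $e(F)\le n$. It also holds for the spinor
varieties with $n\le12$: they have $(d,e(F))=(10,16)$ for $n\le10$, and
$(d,e(F))=(15,32)$ for $n=11,12$. Every other flag variety has $d\ge2n-7$
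and $e(F)_2\le|W|_2\le2^{n-1}$. Thus
$q(F)>10^8\cdot19^{n-9}/2^{n-1}>\tau(n)$, which proves the claim.

In case (E) one has $|G|_{2'}\le32805$ for $n=9$, and $|G|_{2'}\le722925$
for $n=16$. For the other values $n=p^k$ we use $|G|_{2'}<n^{2k+3}$. Each
of these bounds is less than $\tau(n)$.

In case (S) the inequality $|G|_{2'}<\tau(n)$ follows from
Lemma~\ref{lemma:simple-groups}, because
$$
\tau(9)=62208,\quad\tau(12)>10^7,\quad\tau(21)>10^{13},\quad
\tau(40)>10^{28},\quad\tau(n)>2^n.
$$
The only exception is $S=Suz$ with $n=12$. This representation is not
self-dual, so either $F=\P^{11}$ or $d\ge20$. In both cases
$q(F)>10^8>|G|_{2'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:six}]
We may assume that $\alpha_G(F)>1$. By Lemmas~\ref{lemma:six-exceptional},
\ref{lemma:six-small} and~\ref{lemma:six-large}, one has $\alpha_G(F)<6$
unless $F=\P^1$. On $\P^1$ the invariant is half the length of a shortest
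orbit. This length is $12$ for $\A_5$, and at most $6$ for the other finite
groups.
\end{proof}

\medskip

To prove Theorem~\ref{theorem:finite}, we need to produce invariant
sections of $-K_F$ itself. Choose a maximal compact subgroup $K\subset H$
normalized by $G$, with Lie algebra $\mathfrak{k}$. From here on, all
lengths and scalar products are taken with respect to the Killing form. For
$g\in G$, let $\ell(g)$ be the Hilbert--Schmidt norm of $g-1$ on $\h$
divided by $\sqrt{\dim\h}$, so that
$$
\ell(g)^2=2-\frac{2\,\tr(g|\h)}{\dim\h}.
$$
The function $\ell$ is subadditive, and it is invariant under conjugation
and inversion. In particular, $\ell([g,h])\le2\ell(g)$.

Put $U=H^0(F,-K_F)^\vee$. This is the irreducible $H$-module with highest
weight $\lambda$, and we fix a $KG$-invariant Hermitian form on it. The
next estimate is uniform in $H$ and~$P$. Concentration of measure is also
used for character estimates in~\cite{CE}.

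\begin{lemma}
\label{lemma:character}
For every $g\in G$ one has
$$
|\tr(g|U)|\le8\dim U\cdot\exp\big(-|\lambda|^2\ell(g)^2/128\big).
$$
\end{lemma}

\begin{proof}
Let $\theta$ be the highest root. Then $(\theta,\theta+2\rho)=1$. As
$\lambda$ is an average of conjugates of $2\rho$, we get
$|(\lambda,\gamma)|\le1$ for every root $\gamma$.

For $x\in F\subset\P(U)$, let $v_x\in U$ be a unit vector over $x$. Define
$\mu(x)\in i\mathfrak{k}$ by $(\mu(x),\xi)=\langle\xi v_x,v_x\rangle$ for
$\xi\in i\mathfrak{k}$. The map $\mu$ is $KG$-equivariant, and its image is
the $K$-orbit of $\lambda$. Write
$\xi=\xi_0+\sum_{\gamma>0}(z_\gamma e_\gamma+\bar z_\gamma e_{-\gamma})$,
where $\xi_0$ lies in the Cartan subalgebra, $e_{-\gamma}=e_\gamma^*$ and
$(e_\gamma,e_{-\gamma})=1$. If $v_x$ is the highest weight vector, then
$$
\|\xi v_x\|^2-\langle\xi v_x,v_x\rangle^2=
\sum_{\gamma>0}(\lambda,\gamma)|z_\gamma|^2\le\frac{|\xi|^2}{2}.
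$$
Since $K$ is transitive on $F$, the left hand side is at most $|\xi|^2/2$
for every $x$. Twice this quantity at the point $e^{t\xi}x$ is the second
derivative of $\log\|e^{t\xi}v_x\|$. Hence
$\log\|e^\xi v_x\|\le(\mu(x),\xi)+|\xi|^2/2$. Taking
$\xi=(\mu(y)-\mu(x))/2$, we obtain
$$
|\langle v_x,v_y\rangle|\le\|e^\xi v_x\|\,\|e^{-\xi}v_y\|\le
\exp\big(-|\mu(x)-\mu(y)|^2/4\big).
$$
Put $f(x)=|(g-1)\mu(x)|$ and $s=|\lambda|\,\ell(g)$. Integrate over $F$
with respect to the invariant probability measure. Schur's lemma for $U$
and for $\h$ gives
$$
\frac{|\tr(g|U)|}{\dim U}=\Big|\int\langle gv_x,v_x\rangle\Big|\le
\int e^{-f^2/4},\qquad\int f^2=s^2.
$$

Regard $f$ as a function on $K$. It is $2$-Lipschitz, because the operator
$\mathrm{ad}\,\mu(x)$ has norm at most $1$. On a compact manifold with
Ricci curvature at least $\kappa>0$, a $1$-Lipschitz function has variance
at most $1/\kappa$, and it falls below its mean by $t$ with probability at
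most $e^{-\kappa t^2/2}$ (see \cite{Le01}). For $K$ one has $\kappa=1/4$.
Thus $\int f\ge s-4$. If $s\ge16$, then the set where $f\le s/4$ has
measure at most $e^{-s^2/128}$, and so
$\int e^{-f^2/4}\le2e^{-s^2/128}$. If $s<16$, the assertion is trivial,
because $8e^{-2}>1$.
\end{proof}

Since $\alpha_G(F)>1$, there is no $G$-invariant section of $-K_F$. Hence
$\sum_{g\in G}\tr(g|U)=0$, and Lemma~\ref{lemma:character} yields
\begin{equation}
\label{equation:sum}
\sum_{g\ne1}\exp\big(-|\lambda|^2\ell(g)^2/128\big)\ge\frac18.
\end{equation}
We are going to contradict this for classical groups of large rank. Below,
$c$ stands for positive absolute constants, not always the same.

\begin{lemma}
\label{lemma:lengths}
Let $H$ be classical and $n\ge9$. Then $|\lambda|^2\ge cn$, and
$|\lambda|^2\ge cn^2$ if $G$ is permutational. If $g\in G_0$ and $t$ is the
absolute value of the trace of a unitary lift of $g$ to $V$, then
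$\ell(g)^2\ge1-t/n$.
\end{lemma}

\begin{proof}
One has $|\lambda|^2=(\lambda,2\rho)=\sum_{\gamma\in\Phi_P}(\gamma,2\rho)$.
A simple root $\gamma$ satisfies $(\gamma,2\rho)=|\gamma|^2\ge1/(2n)$. So
$2n|\lambda|^2$ is at least the sum of the heights of the roots in
$\Phi_P$. This set contains roots of all heights $1,\ldots,n-3$, which
gives the first bound. There are at most $n$ roots of each height, so
$|\lambda|^2\ge cd^2/n^2$. Together with Lemma~\ref{lemma:permutational},
this gives the second bound.

If $H=\PGL_n$, then $\tr(g|\h)=t^2-1$, and the last assertion follows.
Otherwise choose a lift $\tilde g$ that is an isometry with trace $t\ge0$.
Then
$$
2\big(\dim\h-\tr(g|\h)\big)=n^2-t^2\pm(n-\tr\,\tilde g^2),
$$
with the plus sign for $\PSp_n$ and the minus sign for $\PSO_n$. The
inequality $1-\cos2\varphi\le4(1-\cos\varphi)$ gives
$0\le n-\tr\,\tilde g^2\le4(n-t)$. So the right hand side is at least
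$n(n-t)$ in the first case, and at least $(n-4)(n-t)$ in the second. It
remains to divide by $\dim\h=n(n\pm1)/2$.
\end{proof}

\begin{lemma}
\label{lemma:rank}
The rank of $H$ is bounded by an absolute constant.
\end{lemma}

\begin{proof}
We may assume that $H$ is classical and $n$ is large. We show that the sum
in~\eqref{equation:sum} tends to zero as $n\to\infty$, going through the
cases of Lemma~\ref{lemma:structure} and using Lemma~\ref{lemma:lengths}.

In case (M), lift $g\ne1$ to a signed permutation with non-negative trace.
Let $j\ge1$ be the number of basis vectors that the lift does not fix. Then
$\ell(g)^2\ge j/n$, and there are at most $(2n)^j$ elements with a given
$j$. So the sum is at most $\sum_{j\ge1}(2ne^{-cn})^j$.

In case (E) one has $\ell\ge1$ on $N\setminus\{1\}$. Every element of
$G_0\setminus N$ has a non-trivial commutator with an element of $N$, so
$\ell\ge1/2$ there. An element of $G\setminus G_0$ acts on
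$\mathfrak{sl}_n$ as $\xi\mapsto-a\xi^{\mathsf T}a^{-1}$ with $a$ unitary.
Its trace is at most $n+1$ in absolute value, so $\ell\ge1$. Thus the sum
is at most $|G|e^{-cn}$, while $\log|G|=O(\log^2n)$.

Consider case (S). By a theorem of Liebeck and Shalev \cite{LSh}, every
element of $S$ is a product of $O(\log|S|)$ conjugates of any given
non-trivial element. By~\eqref{equation:no-fixed}, the average of $\ell^2$
over $S$ equals $2$. Hence $\ell(g)\ge c/\log|G|$ for all non-trivial
$g\in S$. Taking commutators with $S$, we extend this to all non-trivial
$g\in G$. So the sum is at most
$$
|G|\exp\big(-cn/\log^2|G|\big).
$$
This tends to zero as long as $\log|G|\le n^{1/4}\log n$. By
Lemma~\ref{lemma:simple-groups}(c), we are left with $S=\A_m$ and $n<m^4$.

For large $m$, such a representation is the restriction of an irreducible
linear representation of $\SS_m$, by \cite{Ra77} and Schur's bound. Let
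$\chi$ be its character. The representation is real, so $H=\PSO_n$ and $G$
lies in the image of $\SS_m$. Either $G$ is permutational, or
$n\ge m(m-3)/2$. In both cases $|\lambda|^2\ge cm^2$. Roichman \cite{Ro96}
proved that there are absolute constants $b>0$ and $u<1$ such that
$$
|\chi(g)|\le\chi(1)\cdot\max(a/m,u)^{bj},
$$
where $j$ is the number of points moved by $g$, and $a$ is the length of
the longest row or column of the Young diagram of $\chi$. Since $a\le m-1$,
we get $\ell(g)^2\ge cj/m$. There are at most $m^j$ permutations with a
given $j$. So the sum is at most $\sum_{j\ge1}(me^{-cm})^j$, which also
tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:finite}]
By Lemma~\ref{lemma:rank}, there are finitely many possibilities for $H$
and $F$. By Jordan's theorem, the group $G\subset\mathrm{GL}(\h)$ has a
normal abelian subgroup $A\subset H$ of bounded index. By \cite{BS53}, the
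group $A$ normalizes a maximal torus of $H$. The $|W|$-th powers of the
elements of $A$ lie in this torus and form a normal subgroup of $G$, which
is trivial by~\eqref{equation:no-fixed}. Since $A$ is diagonalizable on
$\h$, we get $|A|\le|W|^{\dim\h}$. Thus $|G|$ is bounded. The linear
algebraic group $\Aut(F)$ has only finitely many conjugacy classes of
finite subgroups of a given order. This proves
Theorem~\ref{theorem:finite}, and with it Theorem~\ref{theorem:main}.
\end{proof}

\end{document}
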